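\documentclass[reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\dd}{\,\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\title[Failure of Carleson's Theorem on Nearly Flat Tori]{Generic Failure of Carleson's Theorem for Eigenfunction Expansions on Nearly Flat Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{42B08, 42C15, 58J50}

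\begin{document}

\begin{abstract}
We show that Carleson's theorem does not extend to Laplace eigenfunction expansions in dimension two or higher. For a generic smooth metric near the flat metric on $\T^d$, and for some real analytic ones, every nonempty open set supports a continuous function whose expansion diverges almost everywhere on the torus. In addition, every closed manifold of dimension at least two carries a smooth metric for which the squared logarithm in the Rademacher-Menshov theorem is optimal.
\end{abstract}

\maketitle

\section{Introduction}

To a family of unitary operators $U(t)$, $t\in\R$, on an $L^2$ space one associates the maximally modulated singular integral
\begin{equation}\label{carleson}
\mathcal{C}f(x)=\sup_{\mu\in\R}\Big|p.v.\int e^{i\mu t}\,U(t)f(x)\,\frac{\mathrm{d}t}{t}\Big|\,.
\end{equation}

If $U(t)$ is translation by $t$ on the line, the weak $L^2$ bound for $\mathcal{C}$ is Carleson's theorem \cite{Car} on almost everywhere convergence of Fourier series. It has been extended to singular integrals in several variables \cite{Sj}, to polynomial modulations \cite{Lie}, \cite{ZK}, and to some perturbations of the trigonometric system \cite{Mna}. Translation by $(t,t^2)$ leads to the maximally modulated singular Radon transforms which go back to Pierce and Yung \cite{PY}; see Becker \cite{B1}, \cite{B2} and Hsu and Lie \cite{HL}. The question behind the latter work is whether Carleson's theorem survives when the kernel is singular on a curved set.

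We consider this question for the operator that governs the convergence of Fourier expansions in several variables. Let $(M,g)$ be a closed connected Riemannian manifold of dimension $d$. Let $e_1,e_2,\dotsc$ be an orthonormal basis of eigenfunctions of $L=-\Delta_g$, with eigenvalues $\lambda_1\le\lambda_2\le\dotsb$, and put
\[
S_\lambda f=\sum_{\lambda_j\le\lambda}\langle f,e_j\rangle e_j\,,\qquad S^*f=\sup_\lambda|S_\lambda f|\,.
\]
The half wave group $U(t)=e^{-it\sqrt L}$ has kernels singular on geodesic spheres. For this choice the integral in \eqref{carleson} equals $\pi i\sgn(\mu-\sqrt L)f(x)$, so that bounds for $\mathcal{C}$ and for $S^*$ are equivalent. Every metric on the circle is flat, and there Carleson's theorem applies. The case $d\geq2$ is a classical problem, for which we refer to the survey \cite{AIN}.

\begin{problem}\label{problem}
Let $d\ge2$. Does $S_\lambda f$ converge almost everywhere for every $f\in L^2(M)$?
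\end{problem}

For $L^p$ with $p<2$ divergence is known, see \cite{KST}. In the positive direction, the Rademacher-Menshov theorem gives almost everywhere convergence whenever
\begin{equation}\label{RM}
\sum_j|\langle f,e_j\rangle|^2\log^2(j+1)<\infty\,.
\end{equation}
This theorem holds for all orthonormal systems. It is the tool behind the convergence results of Meaney \cite{Mea} on manifolds and of Chen, Duong and Yan \cite{CDY} for more general operators. On the flat torus, Problem \ref{problem} is Luzin's problem for spherical partial sums. There one at least has localization: if $f\in L^2$ vanishes on an open set, then $S_\lambda f\to0$ almost everywhere on that set. This is due to Ashurov \cite{Ash}, and to Carbery and Soria \cite{CS} for Fourier integrals. To our knowledge, Problem \ref{problem} had not been decided for any manifold.

Our main result is that the answer is negative for most metrics near the flat one, and that even localization fails for them.

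\begin{theorem}\label{main}
Let $d\ge2$. There are a neighbourhood $\mathcal{U}$ of the flat metric in the space of smooth metrics on $\T^d$ and a dense $G_\delta$ subset $\mathcal{G}\subset\mathcal{U}$ with the following property. For every $g\in\mathcal{G}$ and every nonempty open $\Omega\subset\T^d$ there is a continuous function $f$, vanishing outside $\Omega$, such that
\[
\limsup_{\lambda\to\infty}|S_\lambda f(x)|=\infty\quad\text{for almost every }x\in\T^d\,.
\]
The set $\mathcal{G}$ contains real analytic metrics arbitrarily close to the flat metric.
\end{theorem}

Menshov \cite{Men} constructed abstract orthonormal systems for which \eqref{RM} cannot be weakened. Our second result produces such systems from smooth metrics.

\begin{theorem}\label{sharp}
Let $M$ be a closed connected manifold of dimension $d\ge2$ and let $\eta>0$. There are a smooth metric on $M$ and an open set $O$ with $\vol(M\setminus O)<\eta\vol(M)$ such that the following holds. For every sequence $0\le w_j=o(\log^2j)$ there is a continuous function $f$ with
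\[
\sum_jw_j|\langle f,e_j\rangle|^2<\infty\quad\text{and}\quad\limsup_{\lambda\to\infty}|S_\lambda f(x)|=\infty\ \text{ for almost every }x\in O\,.
\]
On $\T^d$ and on $S^2$ the metric can be taken arbitrarily close in $C^\infty$ to the flat and the round metric, respectively.
\end{theorem}

Thus \eqref{RM} is the optimal condition of its kind that is valid for all smooth metrics, on any given manifold of dimension at least two.

\begin{remark}
We do not decide Problem \ref{problem} for the flat metric itself, nor the question about the parabola posed in \cite{B1}. By \cite{Ash}, the flat metric is not in $\mathcal{G}$. Theorem \ref{main} does show that a proof of Luzin's conjecture for spherical sums would have to use properties which are destroyed by arbitrarily small analytic perturbations.
\end{remark}

\subsection{Outline of the Proof}
The mechanism behind Theorem \ref{main} is visible for the metric $(1+k^{-2}U(y))^{-1}(\mathrm{d}x^2+\mathrm{d}y^2)$ on $\T^2$. For large $k$ it is close to the flat metric, however large $U$ is. On functions $e^{ikx}b(y)$, its Laplacian acts approximately as $k^2-\partial_y^2+U$. Hence the maximal operators of nearly flat tori control those of all one dimensional Schr\"odinger operators at once. In Section \ref{secmodel} we show that the latter are not uniformly bounded.

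To obtain one metric with a divergent expansion, this perturbation has to be applied infinitely often, to metrics which have lost all symmetry. In Section \ref{secred} we use the KAM theorem to approximate any nearly flat metric by metrics with a fibration by closed geodesics. In Section \ref{secquasi} we average along the fibres and recover the one dimensional operator. Section \ref{secproof} concludes with a category argument.

Theorem \ref{sharp} is proved in Section \ref{secsharp} by a separate construction. We split a degenerate eigenvalue of the round sphere so that the new eigenfunctions resemble translates of a Dirichlet kernel. Their partial sums reproduce the Hilbert matrix in Menshov's example.

Several ingredients are borrowed. Approximation by periodic flows follows the scheme of Anosov and Katok \cite{AK}. Averaging along closed geodesics is Weinstein's method \cite{Wei}; see \cite{AM} for rational directions on tori. The idea of realizing the spectral data of a finite graph by a differential operator is due to Colin de Verdi\`ere \cite{CdV}, and in one dimension it goes back to the strings of Stieltjes and Krein.

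\subsection{Notation}
Functions are complex valued unless stated otherwise, and $\|\cdot\|$ is the $L^2$ norm. We write $X\lesssim Y$ or $X=O(Y)$ if $|X|\le CY$, where $C$ does not depend on the large parameter, which is $k$ in Section \ref{secquasi} and $\ell$ in Section \ref{secsharp}.

A metric on $\T^d=\R^d/\Z^d$ is a positive matrix $g(x)$, and we put $G=g^{-1}$. The space $\mathcal{A}_r$ consists of the real symmetric matrix functions on $\T^d$ with a bounded holomorphic extension to $|\operatorname{Im}x|<r$. Its norm is the supremum of the operator norm on this strip.

For an interval $I$ we put $\Pi_I=\mathbf{1}_I(L)$. Note that $|\Pi_If|\le2S^*f$. By the spectral theorem,
\begin{align}
\|\Pi_Iu-\mathbf{1}_I(\mu)u\|&\le\gamma^{-1}\|(L-\mu)u\|&&\text{if }\dist(\mu,\partial I)\ge\gamma\,,\label{spec1}\\
\|\Pi_I(L-\mu)u\|&\le\gamma\|u\|&&\text{if }I\subset[\mu-\gamma,\mu+\gamma]\,.\label{spec2}
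\end{align}

\section{Reductions}\label{secred}
In this section we reduce divergence to lower bounds for finitely many partial sums. Then we introduce the metrics that will be perturbed.

\subsection{Condensation of Singularities}
Suppose that $O\subset M$ is measurable and that
\begin{equation}\label{open}
\vol\{x\in O:S^*f(x)\le K\}<\delta\,.
\end{equation}
Then the same inequality holds with $S^*f$ replaced by a maximum of finitely many $|S_\lambda f|$, where no $\lambda$ is an eigenvalue. It also holds with a slightly larger $K$. By Chebyshev's inequality, \eqref{open} therefore persists under small perturbations of $f$ in $L^2$.

It also persists under uniformly small perturbations of the metric. Indeed, the Dirichlet form and the $L^2$ inner product depend continuously on $g$ in the uniform norm. Hence so does $(L+1)^{-1}$ in the operator norm, and so does $S_\lambda$ when $\lambda$ is not an eigenvalue.

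\begin{lemma}\label{baire}
Let $\mathcal{B}$ be a Banach space, continuously embedded in $L^2(M)$, in which smooth functions are dense. Suppose that $\|f_n\|_{\mathcal{B}}\le1$ and that $\vol\{x\in O:S^*f_n(x)\le K\}\to0$ for every $K$. Then some $f\in\mathcal{B}$ satisfies $\limsup_{\lambda\to\infty}|S_\lambda f|=\infty$ almost everywhere on $O$.
\end{lemma}

\begin{proof}
Let $\mathcal{B}_K$ be the set of $f\in\mathcal{B}$ satisfying \eqref{open} with $\delta=1/K$. It is open. If $f_0$ is smooth, then $S^*f_0$ is bounded, so $f_0+\varepsilon f_n\in\mathcal{B}_K$ for any fixed $\varepsilon>0$ and all large $n$. Thus $\mathcal{B}_K$ is dense. By Baire's theorem, some $f$ belongs to $\mathcal{B}_K$ for all $K\in\mathbb{N}$. It satisfies $S^*f=\infty$ almost everywhere on $O$.
\end{proof}

\begin{definition}
For $\Omega\subset\T^d$ nonempty and open and $n\ge1$, let $\mathcal{G}(\Omega,n)$ be the set of smooth metrics for which some $f\in C_c^\infty(\Omega)$ with $|f|\le1$ satisfies $\vol\{S^*f\le n\}<1/n$.
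\end{definition}

By the discussion above, $\mathcal{G}(\Omega,n)$ is open in the uniform topology, and one may equivalently allow measurable $f$ with compact support in $\Omega$. A diffeomorphism $\Phi$ pulls $\mathcal{G}(\Omega,n)$ back to $\mathcal{G}(\Phi^{-1}\Omega,n)$.

\subsection{Linear Metrics}
We call a metric on $\T^d$ \emph{linear with frequency $\omega\in\R^d$} if there is a constant $\alpha\in\R^d$ such that $G(x)\alpha=\omega$ for all $x$.

Fix a Diophantine vector $\omega$, so that $|\omega\cdot\xi|\ge c|\xi|^{-\tau}$ for some $c,\tau>0$ and all $\xi\in\Z^d\setminus\{0\}$. We use the theorem of Kolmogorov, Arnold and Moser in the following form, see \cite{Sal} and \cite{BGGS}.

\begin{theorem}\label{KAM}
\leavevmode
\begin{enumerate}
\item The flat metric has an open neighbourhood $\mathcal{U}$ in the $C^\infty$ topology such that for each $g\in\mathcal{U}$ there is a smooth diffeomorphism $\Phi$ of $\T^d$ for which all curves $t\mapsto\Phi(x+t\omega)$ are geodesics of $g$.
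\item Let $g_0$ be linear with frequency $\omega$, let $G_0\in\mathcal{A}_r$, and let $0<r'<r$. Such a $\Phi$ also exists if $G$ is sufficiently close to $G_0$ in $\mathcal{A}_r$. In this case $\Phi-\mathrm{id}$ is holomorphic in $|\operatorname{Im}x|<r'$, and it tends to zero uniformly there as $G\to G_0$.
\end{enumerate}
\end{theorem}

These are the usual smooth and analytic statements for the Hamiltonian $H(x,p)=\frac12p\cdot G(x)p$. For a linear metric,
\[
H(x,\alpha+p)=\tfrac12\alpha\cdot\omega+\omega\cdot p+\tfrac12p\cdot G(x)p
\]
is in Kolmogorov's normal form. It is nondegenerate because $\int G$ is positive definite.

\begin{lemma}\label{linear}
In both parts of Theorem \ref{KAM}, the metric $\Phi^*g$ is linear with frequency $\omega$.
\end{lemma}

\begin{proof}
We write $g$ for $\Phi^*g$ and put $X=\omega\cdot\nabla$. The orbits of $X$ are dense geodesics, so $\nabla_XX=0$ and $|X|_g$ is constant. The Lie derivative of the form $\alpha=g(X,\cdot)$ is
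\[
(\mathcal{L}_X\alpha)(Y)=g(\nabla_XX,Y)+\tfrac12Y|X|_g^2=0\,.
\]
Hence the coefficients of $\alpha$ are constant along the orbits, and therefore constant.
\end{proof}

\subsection{Periodic Metrics}
If a frequency $\omega'$ is rational, the orbits $x+t\omega'$ are closed. We denote by $\overline F$ the average of a function $F$ over these orbits. Equivalently, $\overline F$ is the part of the Fourier series of $F$ with frequencies orthogonal to $\omega'$.

\begin{definition}
A metric is \emph{periodic} if $G\alpha'=\omega'$ for constant vectors $\alpha',\omega'\in\mathbb{Q}^d$ with $\alpha'\cdot\omega'=1$, and if $\overline G$ is constant.
\end{definition}

\begin{lemma}\label{periodic}
Let $g$ be linear with the Diophantine frequency $\omega$, and let $\chi$ be a real smooth function with $\int\chi>0$. There are periodic metrics $g_j\to g$ in $C^\infty$ for which $\overline\chi>0$ everywhere. If $G\in\mathcal{A}_r$, then $G_j\to G$ in $\mathcal{A}_{r'}$ for all $r'<r$.
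\end{lemma}

\begin{proof}
Dividing $\alpha$ and $\omega$ by $(\alpha\cdot\omega)^{1/2}$, we may assume that $\alpha\cdot\omega=1$. Then $G=\omega\omega^T+\Gamma$ with $\Gamma\alpha=0$. Choose rational $\alpha_j\to\alpha$ and $\omega_j\to\omega$ with $\alpha_j\cdot\omega_j=1$, and put
\[
H_j=\omega_j\omega_j^T+(I-\omega_j\alpha_j^T)\,\Gamma\,(I-\alpha_j\omega_j^T)\,.
\]
Then $H_j\alpha_j=\omega_j$, and $H_j\to G$ in $C^\infty$, respectively in $\mathcal{A}_r$. Define
\[
G_j=H_j-\overline{H_j}+\textstyle\int H_j\,,
\]
where the average is taken along $\omega_j$. Then $G_j\alpha_j=\omega_j$ and $\overline{G_j}$ is constant.

Each fixed $\xi\in\Z^d\setminus\{0\}$ satisfies $\xi\cdot\omega_j\ne0$ for large $j$, and the Fourier coefficients of $H_j$ decay uniformly in $j$. Hence $\overline{H_j}-\int H_j\to0$ in $C^\infty$, respectively in $\mathcal{A}_{r'}$. For the same reason $\overline\chi\to\int\chi$ uniformly. All assertions follow for large $j$.
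\end{proof}

\section{A One Dimensional Model}\label{secmodel}
The goal of this section is the following statement. We first prove an analogue for matrices and then transfer it to the circle.

\begin{proposition}\label{model}
Let $K,\delta>0$. There are a real trigonometric polynomial $U$ on $\T$, eigenfunctions $b_1,\dotsc,b_N$ of $-\partial_y^2+U$ with eigenvalues $E_1<\dotsb<E_N$, and a measurable function $b$ with $|b|\le1$, such that
\[
\Big\|b-\sum_{j\le N}b_j\Big\|<\frac\delta N\quad\text{and}\quad\Big|\Big\{y:\max_J\Big|\sum_{j\le J}b_j(y)\Big|\le K\Big\}\Big|<\delta\,.
\]
\end{proposition}

\subsection{Jacobi Matrices}
A \emph{Jacobi matrix} is a real symmetric tridiagonal matrix $A$ with $A_{n,n+1}<0$ for all $n$. Its eigenvalues $E_1<\dotsb<E_N$ are simple. The corresponding real orthonormal eigenvectors $v_j$ have nonzero first and last entries, and $v_1$ can be taken positive. The maximal partial sum in the expansion of the first coordinate vector is
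\[
a(n)=\max_J\Big|\sum_{j\le J}v_j(1)v_j(n)\Big|\,.
\]
We have $a(1)=1$ and $a(n)>0$ for all $n$. Put $Z(A)=\sum_na(n)^2$.

\begin{lemma}\label{jacobi}
For every Jacobi matrix $A$ there is a Jacobi matrix $A'$ of twice the size with $Z(A')\ge Z(A)+1/5$.
\end{lemma}

\begin{proof}
We attach to $A$ one new site in resonance with each eigenvalue.

Consider the matrix with diagonal $\mathbf{d}\in\R^N$ and all entries next to the diagonal equal to $-\tau$. Its eigenvalues are smooth functions of $(\mathbf{d},\tau)$ near $((E_j)_j,0)$, and they are the entries of $\mathbf{d}$ when $\tau=0$. By the implicit function theorem, for small $\tau>0$ we can choose $\mathbf{d}$ so that the resulting Jacobi matrix $B$ has exactly the eigenvalues $E_j$. As $\tau\to0$, its eigenvectors $v_j'$ tend to the coordinate vectors, up to sign. Fix $\tau$ so that $v'_j(j)^2\ge9/10$ for all $j$, and choose the signs so that $v_j(N)v_j'(1)>0$.

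Let $A_\varepsilon$ be $A\oplus B$ with the entries at $(N,N+1)$ and $(N+1,N)$ replaced by $-\varepsilon$. Each $E_j$ is a double eigenvalue of $A\oplus B$. In the basis $(v_j,0)$, $(0,v_j')$ of its eigenspace, the compression of the perturbation is
\[
-\varepsilon\,v_j(N)v_j'(1)\begin{pmatrix}0&1\\1&0\end{pmatrix}.
\]
By first order perturbation theory \cite{Kato}, the eigenvectors number $2j-1$ and $2j$ of $A_\varepsilon$ therefore converge, as $\varepsilon\downarrow0$ and up to sign, to $2^{-1/2}(v_j,v_j')$ and $2^{-1/2}(v_j,-v_j')$. The corresponding terms in the expansion of the first coordinate vector converge to $\frac12v_j(1)(v_j,\pm v_j')$.

In the limit, the partial sum with $2J$ terms is the $J$-th partial sum for $A$ on the first $N$ sites, and it vanishes on the others. The partial sum with $2J-1$ terms has the value $\frac12v_J(1)v_J'(J)$ at the site $N+J$. Since $\sum_Jv_J(1)^2=1$, we get $\liminf_{\varepsilon\downarrow0}Z(A_\varepsilon)\ge Z(A)+9/40$.
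\end{proof}

\subsection{Strings}
\begin{lemma}\label{string}
Let $A$ be a Jacobi matrix of size $N\ge2$, and partition $[0,\frac12]$ into consecutive intervals $I_1,\dotsc,I_N$ of positive length. For every $\varepsilon>0$ there are an even real trigonometric polynomial $U$ and even eigenfunctions $u_1,\dotsc,u_N$ of $-\partial_y^2+U$ on $\T$, with strictly increasing eigenvalues, such that
\[
\Big\|u_j-\sum_nv_j(n)|I_n|^{-1/2}\mathbf{1}_{I_n}\Big\|_{L^2([0,1/2])}<\varepsilon\quad\text{for all }j\,.
\]
\end{lemma}

\begin{proof}
Even eigenfunctions are the eigenfunctions of the Neumann problem on $[0,\frac12]$. Its eigenvalues are simple, so the conclusion is stable under uniformly small even changes of $U$. Hence it suffices to find a smooth $U$ which vanishes near $0$ and $\frac12$.

We may assume that $E_1=0$. Put $\psi=v_1>0$ and $\kappa_n=-A_{n,n+1}\psi(n)\psi(n+1)>0$. Since $A\psi=0$, real vectors $u,v$ satisfy
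\begin{equation}\label{ground}
\langle A(\psi u),\psi v\rangle=\sum_{n<N}\kappa_n\big(u(n+1)-u(n)\big)\big(v(n+1)-v(n)\big)\,.
\end{equation}
Put $s_n=\sum_{i<n}\kappa_i^{-1}$ and $m_\infty=\sum_n\psi(n)^2\delta_{s_n}$. For a nonzero finite positive measure $m$ on $[0,s_N]$, consider the eigenvalue problem
\begin{equation}\label{weak}
\int_0^{s_N}u'v'\dd s=E\int uv\dd m\quad\text{for all }v\in H^1([0,s_N])\,.
\end{equation}
For $m=m_\infty$ the solutions are linear between the points $s_n$. By \eqref{ground}, the eigenvalues are the $E_j$, and the eigenfunctions take the values $v_j(n)/\psi(n)$ at $s_n$.

Next we approximate $m_\infty$. Let $R$ be large, and let $G_n$ be the interval of radius $1/R$ around the common endpoint of $I_n$ and $I_{n+1}$. Put $c_n=\psi(n)|I_n|^{-1/2}$. Choose a smooth $\varphi$ with $0<\varphi\le\max_nc_n$ such that
\[
\varphi=c_n\ \text{ on }I_n\setminus\bigcup_iG_i\,,\qquad\int_{G_n}\varphi^{-2}=R/\kappa_n\,.
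\]
Define
\[
s_R(y)=s_N\int_0^y\varphi^{-2}\Big/\int_0^{1/2}\varphi^{-2}\,,
\]
and let $m_R$ be the image of $\varphi^2\dd y$ under $s_R$. As $R\to\infty$, we have $s_R\to s_n$ in the interior of $I_n$. Hence $m_R\to m_\infty$ weakly.

Define the operator $T_m$ on $H^1$ by
\[
\int(T_mu)'v'\dd s+\int(T_mu)v\dd m=\int uv\dd m\,.
\]
Its nonzero eigenvalues are $(1+E)^{-1}$, with $E$ as in \eqref{weak}. The unit ball of $H^1$ is relatively compact in $C([0,s_N])$, so $\int uv\dd m_R\to\int uv\dd m_\infty$ uniformly for $u,v$ in this ball. Thus $T_{m_R}\to T_{m_\infty}$ in norm. The $N$ nonzero eigenvalues of the limit are simple. Consequently the first $N$ eigenfunctions $u_{j,R}$ for $m_R$, suitably normalized, converge to those for $m_\infty$ in $H^1$, and hence uniformly.

Finally, we change variables in \eqref{weak}. The function $u=u_{j,R}\circ s_R$ solves $-(\varphi^2u')'=E\varphi^2u$ with Neumann conditions, where $E$ is the $j$-th eigenvalue for $m_R$ times a positive constant independent of $j$. Therefore $u_j=\varphi u$ is a Neumann eigenfunction of $-\partial_y^2+\varphi''/\varphi$ with eigenvalue $E$. As $R\to\infty$, it stays bounded and converges to $v_j(n)|I_n|^{-1/2}$ in the interior of $I_n$. Dominated convergence completes the proof.
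\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
We may assume that $\delta<1$. Iterating Lemma \ref{jacobi}, we find $A$ such that $Z=Z(A)$ satisfies $\delta(Z-1)/2>4K^2$. Choose the intervals so that
\[
|I_1|=\frac\delta4\,,\qquad|I_n|=\Big(\frac12-\frac\delta4\Big)\frac{a(n)^2}{Z-1}\quad(n\ge2)\,.
\]
Let $b$ be the even extension of $\mathbf{1}_{I_1}$, and let $b_j=|I_1|^{1/2}v_j(1)u_j$ with $u_j$ from Lemma \ref{string}.

If we replace the $u_j$ by the step functions in that lemma, then $\sum_jb_j=b$ exactly. Moreover, on $I_n$ with $n\ge2$ the maximal partial sum is then
\[
|I_1|^{1/2}a(n)|I_n|^{-1/2}\ge(\delta(Z-1)/2)^{1/2}>2K\,.
\]
The remaining set $\pm I_1$ has measure $\delta/2$. The proposition follows by taking $\varepsilon$ small.
\end{proof}

\section{Quasimodes}\label{secquasi}
We now plant the operator from Proposition \ref{model} into a periodic metric. In this section $\alpha$ and $\omega$ are the rational vectors of that metric, and $X=\omega\cdot\nabla$. If $F$ is smooth and $\overline F=0$, then the equation $Xr=F$ has a smooth solution, namely $r(x)=t_0^{-1}\int_0^{t_0}tF(x+t\omega)\dd t$, where $t_0$ is the period of the flow.

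\begin{proposition}\label{plant}
Let $g$ be periodic and $n\ge1$. Suppose that $\overline\chi>0$ everywhere for some nonnegative $\chi\in C_c^\infty(\Omega)$. There is a real smooth function $Q$ such that the metric with inverse $(1+k^{-2}Q)G$ belongs to $\mathcal{G}(\Omega,n)$ for all large $k$ with $k\alpha\in2\pi\Z^d$.

If $\|G-I\|_{\mathcal{A}_r}<1/2$, then $Q$ is holomorphic in $|\operatorname{Im}x|<r$.
\end{proposition}

\begin{proof}
Let $D=(\det G)^{-1/2}$ be the volume density, and define
\[
\mathcal{M}_kv=e^{ik\alpha\cdot x}D^{-1/2}v\,.
\]
We have $-D^{1/2}\Delta_gD^{-1/2}=P$, where
\[
P=-\sum_{i,j}\partial_iG^{ij}\partial_j+W\,,\qquad W=D^{-1/2}\sum_{i,j}\partial_i(G^{ij}\partial_jD^{1/2})\,.
\]
Since $G\alpha=\omega$ is constant and $\alpha\cdot\omega=1$, it follows that
\[
-\Delta_g\mathcal{M}_k=\mathcal{M}_k(k^2-2ikX+P)\,.
\]
Let $L$ be minus the Laplacian of the perturbed metric. It equals $-(1+k^{-2}Q)\Delta_g$ plus $k^{-2}$ times a fixed vector field. Hence every fixed smooth $v$ satisfies
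\begin{equation}\label{conj}
(L-k^2)\mathcal{M}_kv=\mathcal{M}_k(-2ikXv+Pv+Qv)+O(k^{-1})\,.
\end{equation}

\emph{Choice of $Q$.} Since $d\ge2$ and $\omega$ is rational, there is $\beta\in\Z^d\setminus\{0\}$ with $\beta\cdot\omega=0$. We regard functions on $\T$ as functions of $y=\beta\cdot x$. This preserves their distribution, and $X$ annihilates them. Because $\overline G$ is constant, every smooth $v=v(y)$ satisfies
\[
\overline{Pv}=-c\,v''+\overline Wv\,,\qquad c=\beta\cdot\overline G\beta>0\,.
\]
Apply Proposition \ref{model} with parameters $K,\delta$ to be chosen, and put $Q=cU-\overline W$. Under the assumption on $\|G-I\|_{\mathcal{A}_r}$, the function $\log\det G$ is holomorphic in the strip, and hence so is $Q$.

\emph{Quasimodes.} Choose a smooth $r_j$ with $2iXr_j=Pb_j-\overline{Pb_j}$. By \eqref{conj}, applied to $b_j$ and to $r_j$,
\[
(L-k^2-cE_j)\,\mathcal{M}_k(b_j+k^{-1}r_j)=O(k^{-1})\,.
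\]
Put $E_0=E_1-1$, $E_{N+1}=E_N+1$ and $\nu_J=k^2+c(E_J+E_{J+1})/2$. Write $\Pi_J=\Pi_{(\nu_0,\nu_J]}$ for $1\le J\le N$. The distances between the $\nu_J$ and the numbers $k^2+cE_j$ do not depend on $k$. Thus \eqref{spec1} gives, in $L^2$,
\begin{equation}\label{proj}
\Pi_J\mathcal{M}_kb_j=\mathbf{1}_{j\le J}\,\mathcal{M}_kb_j+O(k^{-1})\,.
\end{equation}

\emph{Localization.} The function $\tilde\chi=\chi/\overline\chi\in C_c^\infty(\Omega)$ has average $1$ on every orbit. Hence there is a smooth $\tilde r_j$ with $-2iX\tilde r_j=(\tilde\chi-1)b_j$. By \eqref{conj},
\[
\mathcal{M}_k((\tilde\chi-1)b_j)=k^{-1}(L-k^2)\mathcal{M}_k\tilde r_j+O(k^{-1})\,.
\]
By \eqref{spec2}, the image of this function under $\Pi_J$ is $O(k^{-1})$ in $L^2$. So \eqref{proj} remains true with $b_j$ replaced by $\tilde\chi b_j$ on the left hand side.

\emph{Conclusion.} Let $f=\mathcal{M}_k(\tilde\chi b)$, which has compact support in $\Omega$. Below, $C$ denotes constants that depend only on $g$ and $\chi$. We have $|f|\le C$. Since $\|b-\sum b_j\|<\delta/N$, summing the errors over $J$ gives
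\[
\Big\|\max_J\Big|\Pi_Jf-\mathcal{M}_k\sum_{j\le J}b_j\Big|\Big\|\le C\delta+O(k^{-1})\,.
\]
By Chebyshev's inequality and Proposition \ref{model}, for $\delta<1$ and large $k$ we get $2S^*f\ge K/C-1$ outside a set of volume $C\delta$. Choosing $K$ large and $\delta$ small, we see that a constant multiple of $f$ witnesses membership in $\mathcal{G}(\Omega,n)$.
\end{proof}

\section{Proof of the Main Theorem}\label{secproof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal{U}$ be as in Theorem \ref{KAM}. Let $(\Omega_i,n_i)$, $i\geq1$, enumerate the pairs formed from a countable base of nonempty open sets and a positive integer. Define
\[
\mathcal{G}=\mathcal{U}\cap\bigcap_i\mathcal{G}(\Omega_i,n_i)\,.
\]
If $g\in\mathcal{G}$ and $\Omega$ is nonempty and open, then $g\in\mathcal{G}(\Omega,n)$ for all $n$. Lemma \ref{baire}, with $\mathcal{B}=C_0(\Omega)$ and $O=\T^d$, provides the required function $f$.

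We show that $\mathcal{G}$ is dense. By Lemma \ref{periodic} and Proposition \ref{plant}, every linear metric with frequency $\omega$ lies in the $C^\infty$ closure of every $\mathcal{G}(\Omega,n)$. For $g\in\mathcal{U}$, we apply this to the linear metric $\Phi^*g$ from Lemma \ref{linear} and the set $\Phi^{-1}\Omega_i$. We obtain that $g$ lies in the closure of $\mathcal{G}(\Omega_i,n_i)$. Thus all the open sets $\mathcal{U}\cap\mathcal{G}(\Omega_i,n_i)$ are dense in $\mathcal{U}$. By Baire's theorem, $\mathcal{G}$ is a dense $G_\delta$.

It remains to find analytic metrics. Put $r_i=1+2^{-i}$ and $G_0=I$. We construct linear metrics $g_i\in\mathcal{G}(\Omega_i,n_i)$ with frequency $\omega$, such that $\|G_i-I\|_{\mathcal{A}_{r_i}}<1/2$ and $\|G_i-G_{i-1}\|_{\mathcal{A}_{r_i}}$ is as small as we please.

Suppose that $g_{i-1}$ is given. Choose $r_i<r'<r<r_{i-1}$ and a nonempty open $\Omega'$ with closure in $\Omega_i$. Lemma \ref{periodic} and Proposition \ref{plant} yield $g'\in\mathcal{G}(\Omega',n_i)$ with $G'$ arbitrarily close to $G_{i-1}$ in $\mathcal{A}_r$. The second part of Theorem \ref{KAM} gives a diffeomorphism $\Phi$, arbitrarily close to the identity on the strip of width $r'$, such that $g_i=\Phi^*g'$ is linear. Then $\Phi^{-1}\Omega'\subset\Omega_i$, so $g_i\in\mathcal{G}(\Omega_i,n_i)$. By Cauchy's estimates, $G_i$ is arbitrarily close to $G_{i-1}$ in $\mathcal{A}_{r_i}$.

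Each $\mathcal{G}(\Omega_i,n_i)$ is open in the uniform topology. If the steps decrease quickly enough, the $G_i$ therefore converge in $\mathcal{A}_1$ to the inverse of a metric which lies in all these sets and is as close to the flat metric as we like.
\end{proof}

\section{Optimality of the Logarithm}\label{secsharp}
Here we prove Theorem \ref{sharp}. We work in a band on the round sphere and perturb the metric in a sequence of thin strips. Each perturbation acts on spherical harmonics which are exponentially small on the earlier strips.

\subsection{The Band}
Let $\sigma(t)=\cosh^{-2}t$. In Mercator coordinates the round metric is $\sigma(t)(\mathrm{d}t^2+\mathrm{d}\theta^2)$. For $q\in\mathbb{N}$ and $b>0$, let
\[
B=(-b,b)\times\R/(2\pi q^{-1}\Z)
\]
carry this metric. We start from a metric on $M$ for which, after multiplication by a constant, an open subset of $M$ is isometric to the product of $B$ and a flat torus of dimension $d-2$. We also want this subset to contain all but an arbitrarily small proportion of the volume.

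On $S^2$ we take the round metric, $q=1$ and $b$ large. On $\T^d$ we take
\[
\big(1-\zeta_0(x_2)\tanh^2(2\pi x_2/q)\big)(\mathrm{d}x_1^2+\mathrm{d}x_2^2)+\mathrm{d}x_3^2+\dotsb+\mathrm{d}x_d^2\,,
\]
where $\zeta_0\in C_c^\infty((-\frac12,\frac12))$ equals $1$ on a symmetric interval of length close to $1$. This metric tends to the flat one as $q\to\infty$. A general $M$ contains a copy of $[-b,b]\times\T^{d-1}$ in a coordinate ball. We extend the product metric from there to $M$ and shrink it outside by a conformal factor.

Fix $a<b$ close to $b$, and let $O=\{|t|<a\}$. We will replace $\sigma$ by a function $\rho(t,\theta)$ such that $\rho-\sigma$ has compact support in $B$ and is arbitrarily small in $C^\infty$. Functions on $B$ are regarded as functions on $M$ which are constant on the torus factor. On them $L=-\rho^{-1}\Delta$, where $\Delta=\partial_t^2+\partial_\theta^2$. We normalize $\mathrm{d}\theta$ to have total mass one. We always assume that $\sigma/2\le\rho\le2\sigma$, so that all $L^2$ norms on $B$ are comparable.

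The construction is an iteration of the following statement.

\begin{proposition}\label{stage}
Let $a\le t_-<t_+\le b$ and $0<\delta<1$. For every sufficiently large even $\ell$ there are a real $V\in C_c^\infty(\{t_-<t<t_+\})$ and $h\in C_c^\infty(\{|t|<t_+\})$ with
\[
\|V\|_{C^i}\lesssim_i\ell^{i+1}\,,\qquad\|h\|_\infty\lesssim1\,,\qquad\|\Delta h\|\lesssim\ell^2\,,
\]
and with the following property. Put $\varepsilon=e^{-\sqrt\ell}$. If $|\rho-\sigma-\varepsilon V|\le\varepsilon^2$ on $\{|t|<t_+\}$, then $\|h\|\le C_0$ and
\begin{equation}\label{lower}
\vol\{x\in O:S^*h(x)\le r\log\ell\}\le C_0(r+\delta)\quad\text{for all }r>0\,.
\end{equation}
Here $C_0$ is independent of $t_\pm$, $\delta$ and $\ell$, while the implicit constants may depend on $t_\pm$ and $\delta$.
\end{proposition}

\subsection{Splitting an Eigenvalue}
Fix $t_-<t_1<t_0<t_2<t_3<t_+$ and put $\sigma_0=\sigma(t_0)$. For $|t|<t_0$ define
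\[
A(t)=\sqrt{2/\pi}\,(\sigma(t)-\sigma_0)^{-1/4}\,,\qquad\psi(t)=\int_0^t\Big(\frac{\sigma_0}{\sigma(s)-\sigma_0}\Big)^{1/2}\dd s\,.
\]
Fix a multiple $p$ of $2q$ with $p(\psi(t_1)-\psi(t_-))>\pi$.

Let $\lambda=\ell(\ell+1)$ and $N=\lfloor\ell^{1/10}\rfloor$. Let $m_0$ be a multiple of $p$ nearest to $\sqrt{\lambda\sigma_0}$, and put $m_n=m_0+pn$ for $|n|\le2N$. Consider the spherical harmonics of degree $\ell$
\[
Y_n=u_n(t)e^{im_n\theta}\,,\qquad u_n''+(\lambda\sigma-m_n^2)u_n=0\,,\qquad\int_\R u_n^2\sigma\dd t=1\,.
\]
Since $\ell-m_n$ is even, $u_n$ is even. We take $u_n(0)>0$. The value of the associated Legendre function at the origin and Stirling's formula give
\[
u_n(0)^2=\frac{2\ell+1}2\,\frac{(\ell+m_n-1)!!}{(\ell+m_n)!!}\,\frac{(\ell-m_n-1)!!}{(\ell-m_n)!!}=A(0)^2+O(N/\ell)\,.
\]
On a compact subinterval of $(-t_0,t_0)$, the Liouville-Green approximation \cite[Chapter 6]{Olv} applies with error $O(1/\ell)$. Expanding its phase to first order in $n$, we obtain there
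\begin{equation}\label{WKB}
u_n=A\cos(\Phi-pn\psi)+O(N^2/\ell)\,,\qquad\Phi(t)=\int_0^t(\lambda\sigma-m_0^2)^{1/2}\,.
\end{equation}

\begin{lemma}\label{toeplitz}
Let $(a_{n'n})_{0\le n,n'<N}$ be Hermitian with $|a_{n'n}|\le1$, and extend it by zero. There is a real $V\in C_c^\infty(\{t_-<t<t_1\})$, with frequencies in $\theta$ among $ps$, $|s|<N$, such that $\|V\|_{C^i}\lesssim_iN^2\ell^i$ and
\[
\int VY_n\overline{Y_{n'}}\dd t\dd\theta=a_{n'n}\quad\text{for }0\le n<N,\ |n'|\le2N\,.
\]
\end{lemma}

\begin{proof}
Write $V=\sum_{|s|<N}V_s(t)e^{ips\theta}$ with $V_{-s}=\overline{V_s}$. It suffices to achieve, for each $0\le s<N$,
\begin{equation}\label{moments}
\int V_su_nu_{n+s}\dd t=a_{n+s,n}\quad\text{for }-N\le n<N\,.
\end{equation}
For $s=0$ the right hand side is real, so we may afterwards replace $V_0$ by its real part.

The interval $2p\psi((t_-,t_1))$ is longer than $2\pi$. Hence it supports a smooth $\vartheta$ whose translates by $2\pi\Z$ sum to $1$. Put
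\[
\Theta_{n,s}=\frac{4p\,\psi'}{\pi A^2}\,\vartheta(2p\psi)\,e^{-2i\Phi+i(2n+s)p\psi}\,.
\]
By \eqref{WKB},
\[
u_{n'}u_{n'+s}=\tfrac12A^2\big(\cos(2\Phi-(2n'+s)p\psi)+\cos(sp\psi)\big)+O(N^2/\ell)\,.
\]
Multiply by $\Theta_{n,s}$ and integrate. The terms containing $e^{-2i\Phi}$ or $e^{-4i\Phi}$ are $O(N/\ell)$ after one integration by parts, since $\Phi'\gtrsim\ell$ and $\Phi''=O(\ell)$. In the remaining term we substitute $\tau=2p\psi$ and get
\[
\int\Theta_{n,s}u_{n'}u_{n'+s}\dd t=\frac1{2\pi}\int\vartheta(\tau)e^{i(n-n')\tau}\dd\tau+O(N^2/\ell)=\delta_{nn'}+O(N^2/\ell)\,.
\]
This $2N\times2N$ matrix differs from the identity by $O(N^3/\ell)$ as an operator on $\ell^\infty$. Thus \eqref{moments} is solved by a linear combination of the $\Theta_{n,s}$ with coefficients of modulus at most $2$. The bounds on $V$ follow.
\end{proof}

For $1\le j\le N$ put $\tau_j=2\pi j/N$, $\kappa_j=1-j/N$ and
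\[
f_j=\frac1N\sum_{n=0}^{N-1}e^{-in\tau_j}Y_n\,,\quad\text{so that}\quad\sum_jf_j=Y_0\,.
\]
Let $V$ be given by Lemma \ref{toeplitz} for the matrix which has the orthogonal vectors $(e^{-in\tau_j})_n$ as eigenvectors, with eigenvalues $\kappa_j$. Put $\mu_j=\lambda(1-\varepsilon\kappa_j)$. Fix $\zeta\in C_c^\infty((-t_+,t_+))$ with $0\le\zeta\le1$ and $\zeta=1$ on $[-t_3,t_3]$.

\begin{lemma}\label{corrector}
If $\rho$ is as in Proposition \ref{stage}, there are $F_j\in C_c^\infty(\{|t|<t_+\})$ with
\[
\|F_j-\zeta f_j\|\lesssim\varepsilon\ell^2\,,\qquad\|(L-\mu_j)F_j\|\lesssim\varepsilon^2\ell^5\,.
\]
\end{lemma}

\begin{proof}
We lift all functions to the round sphere. By the choice of $V$, the function $(V/\sigma-\kappa_j)f_j$ is orthogonal to all spherical harmonics of degree $\ell$. The other eigenvalues have distance at least $2\ell$ from $\lambda$. Hence there is a smooth $r_j$ with
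\[
(-\Delta-\lambda\sigma)r_j=\lambda(V-\kappa_j\sigma)f_j\,,\qquad\|r_j\|\lesssim\ell N^2\le\ell^2\,,
\]
whose frequencies in $\theta$ are among the $m_n$. Direct computation gives
\begin{equation}\label{second}
\big(-\Delta-\mu_j(\sigma+\varepsilon V)\big)(f_j+\varepsilon r_j)=\varepsilon^2\lambda\big(\kappa_jV(f_j+\varepsilon r_j)-(V-\kappa_j\sigma)r_j\big)\,.
\end{equation}
The right hand side is $O(\varepsilon^2\ell^5)$ in $L^2(B)$.

Before cutting off we need an Agmon estimate. There is $c>0$ such that $m_n^2-\lambda\sigma(t)\ge4c^2\ell^2$ for $|t|\ge t_2$. Put
\[
\Psi(t)=\exp\big(c\ell\dist(|t|,\R\setminus(t_2,t_++1))\big)-1\,.
\]
This is a compactly supported Lipschitz function with $|\Psi'|\le c\ell(\Psi+1)$. Let $u$ be smooth, with frequencies in $\theta$ among the $m_n$, and put $H=(-\Delta-\lambda\sigma)u$. We take norms in $L^2(\{|t|<t_++1\},\mathrm{d}t\dd\theta)$. Multiplying $H$ by $\Psi^2\overline u$ and integrating by parts, we find
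\[
\|\partial_t(\Psi u)\|^2+4c^2\ell^2\|\Psi u\|^2\le\|\Psi H\|\|\Psi u\|+2c^2\ell^2(\|\Psi u\|^2+\|u\|^2)\,.
\]
Therefore
\[
\|\partial_t(\Psi u)\|+\ell\|\Psi u\|\lesssim\ell^{-1}\|\Psi H\|+\ell\|u\|\,.
\]
We apply this first to $u=f_j$, for which $H=0$. Then we apply it to $u=r_j$, for which $H=-\lambda\kappa_j\sigma f_j$ on the support of $\Psi$. It follows that $f_j$, $r_j$ and their derivatives in $t$ are $O(e^{-c'\ell})$ in $L^2(\{t_3\le|t|\le t_+\})$, for some $c'>0$.

Put $F_j=\zeta(f_j+\varepsilon r_j)$. The commutator $[\Delta,\zeta]$ adds $O(e^{-c'\ell})$ to the error in \eqref{second}. Replacing $\sigma+\varepsilon V$ by $\rho$ adds $O(\varepsilon^2\ell^2)$.
\end{proof}

\subsection{Partial Sums}
\begin{proof}[Proof of Proposition \ref{stage}]
The $\mu_j$ increase in steps of $\lambda\varepsilon/N$. Let $\Pi_J$ be the spectral projection onto
\[
\big(\mu_1-\tfrac{\lambda\varepsilon}{2N},\ \mu_J+\tfrac{\lambda\varepsilon}{2N}\big]\,.
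\]
Lemma \ref{corrector} and \eqref{spec1} give
\begin{equation}\label{ideal}
\Big\|\max_J\Big|\Pi_J(\zeta Y_0)-\zeta\sum_{j\le J}f_j\Big|\Big\|\lesssim\varepsilon\ell^5\,.
\end{equation}

We compute these partial sums on $O$. Let $\tau,\tau'\in[0,2\pi)$ be congruent to $p(\theta-\psi(t))$ and $p(\theta+\psi(t))$ modulo $2\pi$. By \eqref{WKB},
\[
\sum_{j\le J}f_j=\tfrac12Ae^{im_0\theta}\big(e^{i\Phi}D_J(\tau)+e^{-i\Phi}D_J(\tau')\big)+O(N^3/\ell)\,,
\]
where
\[
D_J(\tau)=\frac1N\sum_{j\le J}\sum_{n=0}^{N-1}e^{in(\tau-\tau_j)}=\frac{1-e^{iN\tau}}N\sum_{j\le J}\frac1{1-e^{i(\tau-\tau_j)}}\,.
\]
Note that $D_N=1$. Since $\psi'>0$, we can choose $\delta'>0$, independent of $\ell$, such that $\tau$, $\tau'$ and $\tau-\tau'$ all have distance at least $\delta'$ from $2\pi\Z$ outside a subset of $O$ of volume $\delta$. Consider a point outside this subset, and let $J$ be maximal with $\tau_J<\tau$. Then $J\gtrsim N$.

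For $0<x\le2\pi-\delta'$ we have
\[
\operatorname{Im}\,(1-e^{ix})^{-1}=\tfrac12\cot(x/2)=x^{-1}+O(1)\,.
\]
Since $0<\tau-\tau_j\le2\pi(J-j+1)/N$ for $j\le J$, it follows that
\[
|D_J(\tau)|\ge\frac{|1-e^{iN\tau}|}{2\pi}\log N-O(1)\,.
\]
On the other hand, $D_J(\tau')=O(1)$. Indeed, if $\tau'>\tau$, then all $\tau_j$ with $j\le J$ have distance at least $\delta'$ from $\tau'$ modulo $2\pi$. If $\tau'<\tau$, the same is true for $j>J$, and we use $D_N=1$. As $A\ge\sqrt{2/\pi}$, we conclude that outside the exceptional subset
\begin{equation}\label{log}
\max_J\Big|\sum_{j\le J}f_j\Big|\ge\frac1{20}|1-e^{iN\tau}|\log N-O(1)\,.
\end{equation}

It remains to replace $\zeta Y_0$, which is large near $|t|=t_0$, by a bounded function. The substitution $z=\tanh t$ shows that $\frac12\int_{-t_0}^{t_0}A^2\sigma\dd t=1$. By \eqref{WKB} we can therefore fix $\chi\in C_c^\infty((-t_0,t_0))$ with $0\le\chi\le1$ such that $\int\chi^2u_0^2\sigma\ge1-\delta^4$ for large $\ell$. Put $h=\chi Y_0$. Then
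\[
\|h\|\le C\,,\qquad\|h-\zeta Y_0\|\le C\delta^2\,,
\]
with $C$ independent of $t_\pm$, $\delta$ and $\ell$. Moreover $\|h\|_\infty\lesssim1$ by \eqref{WKB}, and $\|\Delta h\|\lesssim\ell^2$ because $\|\partial_tY_0\|\lesssim\ell$.

The Rademacher-Menshov inequality \cite{KS} states that $N$ orthogonal functions $h_j$ satisfy
\[
\Big\|\max_J\Big|\sum_{j\le J}h_j\Big|\Big\|\le(2+\log_2N)\Big\|\sum_jh_j\Big\|\,.
\]
Hence $\max_J|\Pi_J(h-\zeta Y_0)|\le\delta\log N$ outside a set of volume $C\delta^2$. Together with \eqref{ideal} and \eqref{log}, this shows that for large $\ell$
\[
2S^*h\ge\big(\tfrac1{20}|1-e^{iN\tau}|-2\delta\big)\log N
\]
on $O$, outside a set of volume $C\delta$. For fixed $t$, the number $N\tau$ is uniformly distributed modulo $2\pi$ as $\theta$ varies. Since $\log N\ge\frac1{11}\log\ell$, we obtain \eqref{lower}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}]
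Put $b_n=a+(b-a)2^{-n}$. For $n\ge1$, apply Proposition \ref{stage} with $(t_-,t_+)=(b_n,b_{n-1})$ and $\delta=1/(n+1)$. Denote the resulting objects by $\ell_n,\varepsilon_n,V_n,h_n$, and put
\[
\rho=\sigma+\sum_n\varepsilon_nV_n\,.
\]
Choosing $\ell_n$ large, in turn, we can make $\|\varepsilon_nV_n\|_{C^n}$ as small as we like. We arrange that $\rho$ is smooth and as close to $\sigma$ as required, and that
\[
\sum_{i>n}\|\varepsilon_iV_i\|_\infty\le\varepsilon_n^2\,,\qquad\|h_n\|_\infty\le(\log\ell_n)^{1/2}\,,\qquad\|Lh_n\|\le\ell_n^3\,.
\]
The functions $V_i$ with $i<n$ vanish on $\{|t|<b_{n-1}\}$. Hence \eqref{lower} holds for every $h_n$ with respect to the single metric defined by $\rho$.

Now let $w_j=o(\log^2j)$, and let $\mathcal{B}$ be the completion of $C^\infty(M)$ in the norm
\[
\|f\|_{\mathcal{B}}=\|f\|_\infty+\Big(\sum_jw_j|\langle f,e_j\rangle|^2\Big)^{1/2}\,.
\]
It is a space of continuous functions. By Weyl's law, $w_j=o(\log^2\lambda_j)$. Splitting the sum at $\lambda_j=\ell_n^6$, we have
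\[
\sum_j\log^2(2+\lambda_j)|\langle h_n,e_j\rangle|^2\le C\log^2\ell_n\,\|h_n\|^2+C\ell_n^{-6}\|Lh_n\|^2\le C'\log^2\ell_n\,.
\]
Since $\|h_n\|\le C_0$, it follows that $\|h_n\|_{\mathcal{B}}=o(\log\ell_n)$. By \eqref{lower}, the functions $h_n/\|h_n\|_{\mathcal{B}}$ satisfy the hypothesis of Lemma \ref{baire}, which provides $f$.
\end{proof}

\end{document}
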